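\documentclass[12pt,a4paper]{amsproc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\To}{\longrightarrow}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\bone}{\mathfrak b=\aleph_1}
\newcommand{\MA}{\mathsf{MA}_{\aleph_1}}
\newcommand{\PFA}{\mathsf{PFA}}

\title{Products of weakly Lindel\"of Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Corson's problem, whether the square of a weakly Lindel\"of Banach space is weakly Lindel\"of, is undecidable, granted the consistency of $\PFA$. We glue uncountably many discrete extensions of one compactum along the dyadic tree and obtain, under $[\bone]$: (a) a compactum $K$ such that $C(K)$ is hereditarily weakly Lindel\"of and $C_p(K)^2$ is not Lindel\"of; (b) for every $n$, an Asplund space $X$ such that $X^n$ is weakly Lindel\"of and $X^{n+1}$ is not; (c) two scattered compacta whose function spaces are weakly Lindel\"of in all finite powers, while their product is not. Under $[\PFA]$, on the contrary, every countable product of weakly Lindel\"of spaces is Lindel\"of. For spaces $C_p(K)$ Martin's axiom suffices, so the compact case of Arhangel'ski\u\i's square problem is independent of $\mathsf{ZFC}$.
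\end{abstract}

\maketitle

\section{Introduction}

Notation and quoted results are collected in Section \ref{prelim}. Is $X\times X$ Lindel\"of in its weak topology whenever the Banach space $X$ is? This problem goes back to Corson's paper \cite{corson} of 1961; see also \cite{ori,cno}. Its companion for the pointwise topology is due to Arhangel'ski\u\i\ (see \cite{arh}): is $C_p(K)^2$ Lindel\"of whenever $C_p(K)$ is, at least for compact $K$? As far as we know, the situation was as follows.
\begin{itemize}
\item The answer is positive for weakly compactly generated spaces \cite{tal}, for spaces whose dual ball is a Corson compactum \cite{ap}, and for dual spaces \cite{ori}. It is positive for $C_p(K)$ when $K$ is strongly zero-dimensional \cite{oku}. Property (C), the convex version of the weak Lindel\"of property, passes to products \cite{pol}.
\item Weakly Lindel\"of spaces of a different kind come from the scattered compacta of Kunen, under $[\mathsf{CH}]$ (see \cite{neg}), and of Todor\v cevi\'c, under $[\bone]$ \cite{tod89}. Their finite powers are weakly Lindel\"of too.
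\item There are Lindel\"of spaces $C_p(Y)$ and $C_p(Z)$ with non-Lindel\"of product \cite{lm,ot}, but $Y$ and $Z$ are different and not compact. There is also a Lindel\"of topological group with non-Lindel\"of square \cite{pw}.
\end{itemize}

We prove that both answers depend on the axioms. They are negative under $[\bone]$, and so under $[\mathsf{CH}]$; one compactum serves for both (Theorem \ref{circle}). They are positive under $[\PFA]$ for Banach spaces, and under $[\MA]$ for the spaces $C_p(K)$ and $C(K)$ with $K$ compact (Corollary \ref{positive}).

The counterexamples use discrete extensions, as does the description, due to Castillo and Salguero Alarc\'on \cite{cs}, of a twisted sum of $c_0$ and $E$ as the space of continuous functions on a discrete extension of $B_{E^*}$ that are linear on the ball. We lay a discrete extension of one compactum along each of $\aleph_1$ branches of the dyadic tree, with the nodes as common isolated points. The values at the nodes then determine every possible limit of certain functions. The copies are attached to each other in the manner of Kunen and Todor\v cevi\'c, except that the attaching maps lose information: they can nearly preserve any one vector of $E$, but never a certain pair of vectors.

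The positive half is a separate argument. It is a dichotomy for uncountable families of continuous functions (Theorem \ref{dich}). The closest earlier work we know is the use of Martin's axiom by Okunev and Reznichenko \cite{or} to metrize separable compacta with Lindel\"of function spaces.

\section{Preliminaries}\label{prelim}

\subsection{Discrete extensions and twisted sums}
Scalars are real, compacta are Hausdorff, and dual balls carry the weak* topology. A \emph{countable discrete extension} \cite{mp} of a compactum $F$ is a compactum $F\cup\omega$ obtained by adding countably many isolated points. Given a closed subspace $E\subset C(F)$, the pullback space
\begin{equation}\label{pb}
Z=\{g\in C(F\cup\omega): g|_F\in E\}
\end{equation}
fits into an exact sequence $0\To c_0\To Z\To E\To0$. By \cite[Theorem 4.1]{cs}, every twisted sum of $c_0$ and $E$ arises in this way with $F=B_{E^*}$.

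For nonempty metrizable $F$ we fix a sequence $(z_j)_{j<\omega}$ in $F$ having every point of $F$ as a cluster point, and we use the extension
\[
(F\times\{0\})\cup\{(z_j,2^{-j}):j<\omega\}.
\]

\subsection{The Lindel\"of property and tightness}
We write $C_p(K)$ for $C(K)$ with the pointwise topology. A \emph{condensation point} of a family $(x_\alpha)_{\alpha\in\Gamma}$ is a point each of whose neighbourhoods contains $x_\alpha$ for uncountably many $\alpha$. In a Lindel\"of space every uncountable family has one. A space that is not hereditarily Lindel\"of contains points $x_\xi$ and open sets $V_\xi\ni x_\xi$, $\xi<\omega_1$, with $x_\eta\notin V_\xi$ for $\xi<\eta$.

A space is \emph{countably tight} if every point in the closure of a set is in the closure of a countable subset of it. We quote the following results, which are needed only in Section \ref{martin}.
\begin{enumerate}
\item[(T1)] Finite products and continuous Hausdorff images of countably tight compacta are countably tight \cite[3.12.8]{eng}.
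\item[(T2)] (Baturov, see \cite[Ch.~III]{arh}.) If $Z$ is $\sigma$-compact, then every subspace of $C_p(Z)$ without uncountable closed discrete subsets is Lindel\"of.
\item[(T3)] (Asanov, see \cite[Ch.~I]{arh}.) If $C_p(K)$ is Lindel\"of, then $K$ is countably tight.
\item[(T4)] $[\MA]$ If $C(K)$ is weakly Lindel\"of, then the space $P(K)$ of Radon probabilities is countably tight \cite{fpr}.
\item[(T5)] $[\PFA]$ If $X$ is weakly Lindel\"of, then $B_{X^*}$ is countably tight \cite{mcp}.
\end{enumerate}
The last two are proved in those papers under the weaker assumption of property (C).

\subsection{Set theory}
We write $\le^*$ for eventual domination in $\omega^\omega$. The hypothesis $[\bone]$ provides a $\le^*$-increasing, $\le^*$-unbounded sequence $(u_\beta)_{\beta<\omega_1}$ of increasing functions. Every uncountable subfamily of it is unbounded. Martin's axiom for $\aleph_1$ dense sets, $\MA$, is consistent relative to $\mathsf{ZFC}$. The proper forcing axiom $\PFA$ implies it and is consistent relative to a supercompact cardinal.

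We fix injections $e_\beta:\beta\to\omega$, $\beta<\omega_1$, such that $\{e_\beta|\delta:\beta\ge\delta\}$ is countable for each $\delta<\omega_1$. They come from the usual construction of an Aronszajn tree \cite[II.5]{kunen}. We also fix distinct points $r_\alpha\in2^\omega$, $\alpha<\omega_1$, and put
\[
\Delta(\alpha,\beta)=\min\{n:r_\alpha(n)\neq r_\beta(n)\}\qquad(\alpha\ne\beta).
\]

\section{Stairway to heaven}

The next lemma tells us which copies to attach to which, and by what map. It is the only place where $[\bone]$ is used. It combines two devices of Todor\v cevi\'c: the sets $C_\beta$ are modelled on \cite[Ch.~2]{tod89}, and the colouring is a version of his square-bracket operation \cite{tod87}.

\begin{lem}\label{ladder} $[\bone]$ There are sets $C_\beta\subset\beta$ and numbers $c(\alpha,\beta)\in\omega$, for $\alpha<\beta<\omega_1$, with the following properties.
\begin{enumerate}
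\item For all $\beta$ and $n$, the set $\{\alpha\in C_\beta:\Delta(\alpha,\beta)\le n\}$ is finite.
\item Let $m\geq1$, let $\cA$ be an uncountable family of pairwise disjoint injective $m$-tuples of countable ordinals, and let $k_1,\dots,k_m\in\omega$. Then there are $a,b\in\cA$ with $\max a<\min b$ such that $a_i\in C_{b_i}$ and $c(a_i,b_i)=k_i$ for $i=1,\dots,m$.
\end{enumerate}
\end{lem}

\begin{proof}
Split $\omega_1$ into stationary sets $S_p$, indexed by the countably many continuous functions $p:2^\omega\to\omega$. Define
\begin{align*}
C_\beta&=\{\alpha<\beta: e_\beta(\alpha)\le u_\beta(\Delta(\alpha,\beta))\},\\
[\alpha\beta]&=\min\big(\{\xi:\alpha\le\xi<\beta,\ e_\beta(\xi)\le\Delta(\alpha,\beta)\}\cup\{\beta\}\big),
\end{align*}
and let $c(\alpha,\beta)=p(r_\beta)$, where $[\alpha\beta]\in S_p$. Assertion (1) holds because $e_\beta$ is injective and $u_\beta$ is increasing.

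To prove (2), shrink $\cA$ so that a single $p$ satisfies $p(r_{a_i})=k_i$ for all $a\in\cA$ and all $i$. Write $a|n=(r_{a_1}|n,\dots,r_{a_m}|n)$. After discarding countably many tuples, every value $a|n$ taken on $\cA$ is taken uncountably often. There are only countably many such values. Hence all $\delta$ in some closed unbounded set of limit ordinals have this property: for $a\in\cA$, $n<\omega$ and $\gamma<\delta$ there is $a'\in\cA$ with entries in $(\gamma,\delta)$ and $a'|n=a|n$. Fix such a $\delta$ in $S_p$.

Choose an uncountable $\cB\subset\cA$ whose tuples lie above $\delta$ and such that $e^i=e_{b_i}|(\delta+1)$ does not depend on $b\in\cB$. Put $n_0=\max_i e^i(\delta)$.

We claim that for each $n\ge n_0$ there is a finite family $\cA_n\subset\cA$ of tuples below $\delta$ such that every $b\in\cB$ admits $a\in\cA_n$ with
\begin{equation}\label{bracket}
\Delta(a_i,b_i)\ge n\quad\text{and}\quad[a_ib_i]=\delta\qquad(i=1,\dots,m).
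\end{equation}
It is enough to treat each of the finitely many values $t$ of $b|n$ separately. Pick distinct $d^0,\dots,d^m\in\cA$ with $d^j|n=t$. Pick $l>n$ so that, for each $i$, the $m+1$ sequences $r_{d^j_i}|l$ are distinct. Let $\gamma<\delta$ bound the finite set $\{\xi<\delta:\min_i e^i(\xi)\le l\}$. Put into $\cA_n$ tuples $a^0,\dots,a^m\in\cA$ with entries in $(\gamma,\delta)$ and $a^j|l=d^j|l$.

Now let $b\in\cB$ satisfy $b|n=t$. For each $i$, at most one $j$ has $r_{a^j_i}|l=r_{b_i}|l$. So some $a=a^j$ satisfies $n\le\Delta(a_i,b_i)<l$ for all $i$. Since $e^i(\delta)\le n$, while $e^i(\xi)>l$ for $a_i\le\xi<\delta$, we get $[a_ib_i]=\delta$. The claim is proved.

Put $v(n)=\max\{e^i(a_i):a\in\cA_n,\ 1\le i\le m\}$ for $n\geq n_0$. There is $b\in\cB$ with $u_{\min b}\not\le^*v$. Since $u_{\min b}\le^*u_{b_i}$, some $n\ge n_0$ has $u_{b_i}(n)>v(n)$ for all $i$. Take $a\in\cA_n$ as in \eqref{bracket}. Then
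\[
e_{b_i}(a_i)\le v(n)<u_{b_i}(n)\le u_{b_i}(\Delta(a_i,b_i)),
\]
so $a_i\in C_{b_i}$. Finally, $c(a_i,b_i)=p(r_{b_i})=k_i$ because $\delta\in S_p$.
\end{proof}

\section{Tangled up in blue}

Throughout this section we assume $[\bone]$ and keep $C_\beta$ and $c$ as in Lemma \ref{ladder}. Let $T=2^{<\omega}$. For $\alpha\in C_\beta$ fix an initial segment $t_{\alpha\beta}$ of $r_\alpha$, of length greater than $\Delta(\alpha,\beta)$, so that for each $\beta$ the nodes $t_{\alpha\beta}$ are pairwise incomparable. This is possible by Lemma \ref{ladder}(1), since nodes with different values of $\Delta(\alpha,\beta)$ are automatically incomparable.

The construction depends on the following data:
\begin{itemize}
\item a nonempty metrizable compactum $F$, with its sequence $(z_j)$;
\item a nonempty set $J\subset\omega$ and continuous maps $\varphi_k:F\to F$, $k\in J$;
\item a closed subspace $E\subset C(F)$ such that $f\circ\varphi_k\in E$ for $f\in E$ and $k\in J$.
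\end{itemize}
Let $\mathcal S$ be the set of compositions of one or more maps $\varphi_k$.

Put $F_\beta=\{\beta\}\times F$ and $L=T\cup\bigcup_{\beta<\omega_1}F_\beta$. We call the sets $F_\beta$ \emph{fibres}. For $t\in T$, let $[t]\subset L$ be the union of $\{s\in T:t\subseteq s\}$ and the fibres $F_\beta$ with $t\subset r_\beta$. Define by recursion
\begin{equation}\label{U}
U_\beta=F_\beta\cup\{r_\beta|j:j<\omega\}\cup\bigcup_{\alpha\in C_\beta,\ c(\alpha,\beta)\in J}\big(U_\alpha\cap[t_{\alpha\beta}]\big).
\end{equation}
The union is disjoint, and we call the sets $U_\alpha\cap[t_{\alpha\beta}]$ in it the \emph{blocks} of $U_\beta$. Define $h_\beta:U_\beta\to F$ by
\[
h_\beta(\beta,z)=z,\qquad h_\beta(r_\beta|j)=z_j,\qquad
h_\beta=\varphi_{c(\alpha,\beta)}\circ h_\alpha\ \text{ on }U_\alpha\cap[t_{\alpha\beta}].
\]
Declare $O\subset L$ open if for each $(\beta,z)\in O$ there are $n$ and an open set $G\ni z$ with $[r_\beta|n]\cap h_\beta^{-1}(G)\subset O$. This is a topology in which the nodes are isolated.

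\begin{lem}
The space $L$ is Hausdorff and locally compact. The sets $[t]$ are clopen, the sets $U_\beta$ are compact and open, and the maps $h_\beta$ are continuous.
\end{lem}

\begin{proof}
If $n$ is at least the length of $t$, then $[r_\beta|n]$ is contained in $[t]$ or disjoint from it. So $[t]$ is clopen.

We check by induction that $h_\beta^{-1}(G)$ is open for open $G\subset F$. At points of $F_\beta$ this is the definition. Every other point of this set that is not a node lies in a subset of the form $[t_{\alpha\beta}]\cap h_\alpha^{-1}(\varphi_k^{-1}(G))$, which is open. Hence $U_\beta$ is open and $h_\beta$ is continuous. Two points of one fibre $F_\beta$ are separated by $h_\beta$, and any other two points by some $[t]$.

Compactness also follows by induction. Given an open cover of $U_\beta$, the compactness of $F$ yields $n$ such that finitely many of its members cover $U_\beta\cap[r_\beta|n]$. The rest of $U_\beta$ consists of $n$ nodes and the finitely many blocks with $\Delta(\alpha,\beta)<n$, and these are compact.
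\end{proof}

Let $K=L\cup\{\infty\}$ be the one-point compactification. Each set $F_\beta\cup\{r_\beta|j:j<\omega\}$ is a copy of the discrete extension $F\cup\omega$. In particular $T$ is dense, and $K$ is a separable countable discrete extension of $K\setminus T$. For a function $g$ on $K$ write $g_\beta(z)=g(\beta,z)$. Imposing \eqref{pb} along every branch $r_\beta$, we define
\[
X=\{g\in C(K):g_\beta\in E\text{ for all }\beta<\omega_1\}.
\]
This is a twisted sum of $c_0(T)$ and the space of its restrictions to $K\setminus T$. We regard elements of $X^n$ and $E^n$ as functions into $\R^n$, and $|\cdot|$ is the maximum norm there.

\begin{lem}\label{facts}\leavevmode
\begin{enumerate}
\item If $g\in C(K,\R^n)$, $\beta<\omega_1$ and $\e>0$, then there is a node $s\subset r_\beta$ such that $|g-g_\beta\circ h_\beta|<\e$ on $U_\beta\cap[s]$.
\item If $\gamma\ne\beta$ and $F_\gamma$ meets $U_\beta$, then $\gamma<\beta$, the fibre $F_\gamma$ lies in a block of $U_\beta$, and the map $z\mapsto h_\beta(\gamma,z)$ belongs to $\mathcal S$.
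\item Every Radon measure on $K$ is concentrated on the union of $T\cup\{\infty\}$ and countably many fibres.
\end{enumerate}
\end{lem}

\begin{proof}
The continuous function $g-g_\beta\circ h_\beta$ vanishes on $F_\beta$, which is the intersection of the decreasing compact sets $U_\beta\cap[r_\beta|j]$. This gives (1). Assertion (2) follows from \eqref{U} by induction on $\beta$. By (2), a compact subset of $L$ meets only countably many fibres, so (3) follows from inner regularity.
\end{proof}

The two propositions below translate properties of the maps $\varphi_k$ into properties of the powers of $X$.

\begin{prop}\label{yes}
Let $n\ge1$. Suppose that for every $f\in E^n$ and every finite positive Borel measure $\nu$ on $F$,
\begin{equation}\label{approx}
\inf_{k\in J}\int_F|f\circ\varphi_k-f|\,d\nu=0.
\end{equation}
Then $X^n$ is hereditarily Lindel\"of in the weak topology.
\end{prop}

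\begin{proof}
Suppose not. Every weak neighbourhood of $g\in X^n$ contains a set $\{g':\int|g'-g|\,d\mu\le\e\}$ with $\mu\in P(K)$ and $\e>0$. So, after passing to an uncountable subfamily and scaling, there are $\e>0$, functions $g^\xi\in X^n$ with $|g^\xi|\le1$, and $\mu_\xi\in P(K)$ such that
\begin{equation}\label{far}
\int|g^\eta-g^\xi|\,d\mu_\xi>5\e\qquad(\xi<\eta<\omega_1).
\end{equation}
By Lemma \ref{facts}(3) there are finite sets $D_\xi\subset T\cup\{\infty\}$ and $A_\xi\subset\omega_1$ such that $H_\xi=D_\xi\cup\bigcup_{\alpha\in A_\xi}F_\alpha$ has $\mu_\xi(H_\xi)>1-\e$.

We thin out the family several times. First, we may assume that $D_\xi=D$ and that the sets $A_\xi$ form a $\Delta$-system with root $A$, where $A_\xi\setminus A$ is enumerated by an $m$-tuple $a^\xi$ lying entirely below $a^\eta$ for $\xi<\eta$. Let $f^\xi_i\in E^n$ and $\nu^\xi_i$ be the restrictions of $g^\xi$ and $\mu_\xi$ to the fibre $F_{a^\xi_i}$. The compactum $H=D\cup\bigcup_{\alpha\in A}F_\alpha$ is metrizable. Using separability, \eqref{approx} and Lemma \ref{facts}(1), we may also assume that there are $k_i\in J$ and $s_i\in T$ such that, for all $\xi,\eta$ and $1\le i\le m$:
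\begin{enumerate}
\item[(a)] $|g^\eta-g^\xi|<\e$ on $H$, and $|f_i^\eta-f_i^\xi|<\e$ on $F$;
\item[(b)] $\int|f^\xi_i\circ\varphi_{k_i}-f^\xi_i|\,d\nu^\xi_i<\e/m$;
\item[(c)] $s_i\subset r_{a^\xi_i}$, and $|g^\xi-f^\xi_i\circ h_{a^\xi_i}|<\e$ on $U_{a^\xi_i}\cap[s_i]$.
\end{enumerate}

Lemma \ref{ladder} gives $\xi<\eta$ with $a^\xi_i\in C_{a^\eta_i}$ and $c(a^\xi_i,a^\eta_i)=k_i$ for all $i$. (If $m=0$, take any $\xi<\eta$.) Each point $x=(a^\xi_i,z)$ then belongs to $U_{a^\eta_i}\cap[s_i]$, and $h_{a^\eta_i}(x)=\varphi_{k_i}(z)$. By (c) and (a),
\[
|g^\eta(x)-g^\xi(x)|\le2\e+|f^\xi_i(\varphi_{k_i}(z))-f^\xi_i(z)|.
\]
Together with (a) and (b), this bounds the integral in \eqref{far} over $H_\xi$ by $3\e$. The complement of $H_\xi$ contributes at most $2\e$, a contradiction.
\end{proof}

For $f\in E^n$, let $f^{(\beta)}$ be equal to $f\circ h_\beta$ on $U_\beta$ and to $0$ on $K\setminus U_\beta$. It is continuous, and Lemma \ref{facts}(2) gives
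\begin{equation}\label{trace}
(f^{(\beta)})_\gamma\in\{0\}\cup\{f\circ\psi:\psi\in\mathcal S\}\qquad(\gamma\ne\beta).
\end{equation}
In particular $f^{(\beta)}\in X^n$. The discrete extensions now force the shape of every continuous limit of these functions.

\begin{lem}\label{limit}
Let $f\in E^n$ be nonzero and let $\cU$ be an ultrafilter on $\omega_1$. If the pointwise limit $g=\lim_\cU f^{(\beta)}$ is continuous on $K$, then there is $\gamma<\omega_1$ such that $\lim_\cU r_\beta=r_\gamma$ and $g_\gamma=f$.
\end{lem}

\begin{proof}
Let $r=\lim_\cU r_\beta\in2^\omega$. For each $j$ we have $r_\beta|j=r|j$ for $\cU$-almost all $\beta$, and hence $g(r|j)=f(z_j)$. These values do not tend to $0=g(\infty)$. So the nodes $r|j$ have a cluster point in $L$. That point belongs to every $[r|j]$, so it lies in a fibre $F_\gamma$ with $r_\gamma=r$. By Lemma \ref{facts}(1), $f(z_j)-g_\gamma(z_j)\to0$. Since $(z_j)$ clusters at every point of $F$, we conclude that $g_\gamma=f$.
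\end{proof}

\begin{prop}\label{no}
Suppose that $f\in E^n$ is not in the pointwise closure of $\{0\}\cup\{f\circ\psi:\psi\in\mathcal S\}$. Then $\{f^{(\beta)}:\beta<\omega_1\}$ is an uncountable closed discrete subset of $C_p(K)^n$. Consequently, $X^n$ is Lindel\"of in neither the pointwise nor the weak topology.
\end{prop}

\begin{proof}
It suffices to show that each $g\in C_p(K)^n$ has a neighbourhood containing $f^{(\beta)}$ for only finitely many $\beta$. Otherwise $g=\lim_\cU f^{(\beta)}$ for a free ultrafilter $\cU$. Lemma \ref{limit} gives $\gamma$ with $f=g_\gamma=\lim_\cU(f^{(\beta)})_\gamma$. By \eqref{trace}, this contradicts the hypothesis.
\end{proof}

\section{The circle game}

Three choices of the data give three counterexamples.

\subsection{A weakly Lindel\"of $C(K)$ whose square is not weakly Lindel\"of}

A real continuous function on the circle takes all its values on some semicircle. The inclusion of the circle in the plane does not.

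\begin{thm}\label{circle} $[\bone]$ There is a separable compactum $K$ such that $C(K)$ is hereditarily Lindel\"of in the weak and pointwise topologies, while $C(K)\times C(K)$ is Lindel\"of in neither.
\end{thm}

\begin{proof}
Let $F$ be the unit circle $\T\subset\R^2$, and let $E=C(\T)$ and $J=\omega$. Thus $X=C(K)$. Let $(\varphi_k)$ be a uniformly dense sequence in the set of continuous maps $\T\to\T$ whose range lies in some closed semicircle.

We check \eqref{approx} for $n=1$. Let $f\in C(\T)$, $\nu$ and $\e>0$ be given. Some closed semicircle $I$ contains both a maximum point and a minimum point of $f$, and so $f(I)=f(\T)$. Choose disjoint nonempty compact sets $Q_1,\dots,Q_l\subset\T$, on each of which $f$ oscillates by less than $\e$, with $\nu(\T\setminus\bigcup Q_j)<\e$. Pick $w_j\in I$ with $f(w_j)\in f(Q_j)$. As $I$ is an arc, Tietze's theorem gives a continuous $\varphi:\T\to I$ equal to $w_j$ on $Q_j$. Then
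\[
\int|f\circ\varphi-f|\,d\nu\le\e\,\nu(\T)+2\e\|f\|.
\]
Since $\varphi$ is a uniform limit of maps $\varphi_k$, \eqref{approx} follows and Proposition \ref{yes} applies.

Now let $f\in E^2$ be the inclusion $\T\to\R^2$. For every $\psi\in\{0\}\cup\mathcal S$ there is a Euclidean unit vector $v$ with $\langle v,\psi(z)\rangle\ge0$ for all $z$. One of the four points $z=(\pm1,0),(0,\pm1)$ has $\langle v,z\rangle\le-1/\sqrt2$, and there $\|\psi(z)-z\|_2\ge1/\sqrt2$. So Proposition \ref{no} applies.
\end{proof}

Thus the real space $C(K)$ is weakly Lindel\"of and the complex one is not. The components of $K$ are points and circles. By \cite{oku}, no zero-dimensional compactum has the properties in the theorem.

\subsection{The property can fail first at any given power}

Here we use the discrete extension of a dual ball, exactly as in \cite{cs}.

\begin{thm} $[\bone]$ For every $n\ge1$ there is an Asplund subspace $X$ of $\ell_\infty$ such that $X^n$ is hereditarily weakly Lindel\"of and $X^{n+1}$ is not weakly Lindel\"of.
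\end{thm}

\begin{proof}
Let $E=\ell_2^{n+1}$, viewed as the space of linear functions on the Euclidean ball $F=B_{E^*}$. Let $(\varphi_k)_{k<\omega}$ be a dense sequence in the set of orthogonal projections of rank $n$.

For $f\in E^n$ there is an orthogonal projection $P$ of rank $n$ with $f\circ P=f$. This gives \eqref{approx}. On the other hand, all members of $\{0\}\cup\mathcal S$ are linear maps with determinant $0$, so the inclusion $F\to\R^{n+1}$ is not in their pointwise closure. Propositions \ref{yes} and \ref{no} give the assertions about powers.

Restriction to the dense set $T$ embeds $X$ isometrically in $\ell_\infty$. Each $g\in X$ equals $g(\infty)$ outside a $\sigma$-compact subset of $L$, and hence on all but countably many fibres. As $g$ is linear on fibres, $g(\infty)=0$. So the members of a separable subspace $Y\subset X$ all vanish outside $T\cup\bigcup_{\beta<\delta}F_\beta$, for some $\delta<\omega_1$. Representing functionals by measures, we see that $Y^*$ is the closed span of the evaluations at nodes and the finite-dimensional spaces $\{g\mapsto e^*(g_\beta):e^*\in E^*\}$, $\beta<\delta$. Hence $Y^*$ is separable, and $X$ is Asplund.
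\end{proof}

\subsection{Two scattered compacta}

With two different factors no connectedness is needed.

\begin{thm} $[\bone]$ There are separable scattered compacta $K_0$ and $K_1$ such that all finite powers of $C(K_0)$ and of $C(K_1)$ are hereditarily weakly Lindel\"of, while $C_p(K_0)\times C_p(K_1)$ is not Lindel\"of.
\end{thm}

\begin{proof}
Let $F$ be a point and $E=\R$. For $i=0,1$, let $K_i$ and $U^i_\beta$ be obtained from $J=\{i\}$. A nonempty subset of $L$ has an isolated point: either a node, or its fibre of least index. So $K_i$ is scattered. Condition \eqref{approx} is trivial for every $n$.

Suppose that the pairs $(1_{U^0_\beta},1_{U^1_\beta})$ converge in $C_p(K_0)\times C_p(K_1)$ along a free ultrafilter $\cU$. Lemma \ref{limit}, applied to both coordinates, gives one and the same $\gamma$ with $F_\gamma\subset U^0_\beta\cap U^1_\beta$ for $\cU$-almost all $\beta$. Take such a $\beta\ne\gamma$. Then $r_\gamma$ extends nodes $t_{\alpha\beta}$ and $t_{\alpha'\beta}$ with $c(\alpha,\beta)=0$ and $c(\alpha',\beta)=1$. These nodes are incomparable, a contradiction. Thus the family of pairs has no condensation point.
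\end{proof}

\section{With a little help from my friends}\label{martin}

We now drop $[\bone]$ and the notation of the construction.

\subsection{A dichotomy under Martin's axiom}

Let $K$ be a compactum of weight at most $\aleph_1$. Let $(N_i)_{i<\omega_1}$ be a continuous increasing chain of countable elementary submodels of a sufficiently large $H_\theta$, with $K\in N_0$ and $N_i\in N_{i+1}$. Put $\delta_i=N_i\cap\omega_1$, so that $\delta_i\ge i$. Let $B_i$ be the norm closure of $C(K)\cap N_i$, and define
\[
R_i=\{(s,t)\in K^2:y(s)=y(t)\text{ for all }y\in B_i\},\qquad P_i=R_i\cap N_{i+1}.
\]
Every term of an $\omega_1$-sequence belonging to one of the models lies in some $N_i$. Hence $C(K)=\bigcup_iB_i$, and the closed sets $R_i$ decrease to the diagonal. By the Stone--Weierstrass theorem, $B_i$ consists of the functions that separate no pair in $R_i$. The next lemma, which holds in $\mathsf{ZFC}$, replaces $R_i$ by countably many pairs at each level.

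\begin{lem}\label{pairs}
If $x\in C(K)\setminus B_j$, then there are $i\ge j$ and $(s,t)\in P_i$ with $x(s)\ne x(t)$.
\end{lem}

\begin{proof}
Suppose that the closed set $R=\{(s,t):x(s)=x(t)\}$ contains $P_i$ for all $i\ge j$. We show by induction that $R_j\cap N_i\subset R$ for all $i>j$. The case $i=j+1$ is assumed, and limit steps follow from the continuity of the chain.

Assume the inclusion for some $i>j$, and let $(s,t)\in R_j\cap N_{i+1}$. Since $R_j\in N_i$, elementarity provides pairs in $R_j\cap N_i$ at which any finitely many functions from $C(K)\cap N_i$ take values arbitrarily close to their values at $s$ and $t$. By compactness there is
\[
(s',t')\in\overline{R_j\cap N_i}\quad\text{with}\quad(s,s'),(t,t')\in R_i.
\]
All parameters of this statement belong to $N_{i+1}$, so we may take $(s',t')\in N_{i+1}$. Then $(s,s')$ and $(t,t')$ are in $P_i$, while $(s',t')\in R$ by the inductive hypothesis. Thus $x(s)=x(s')=x(t')=x(t)$, which completes the induction.

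The set $R_j$ has density at most $\aleph_1$, so $\bigcup_i(R_j\cap N_i)$ is dense in it. Therefore $R_j\subset R$, that is, $x\in B_j$.
\end{proof}

In the following proof, countable tightness yields the countable chain condition, as it does in Szentmikl\'ossy's theorem on compact $S$-spaces \cite{sz}.

\begin{thm}\label{dich} $[\MA]$ Let $K$ be a countably tight compactum, let $(x_\alpha)_{\alpha<\omega_1}$ be a family in $C(K)$ and let $\e>0$. There is an uncountable $\Gamma\subset\omega_1$ for which one of the following holds.
\begin{enumerate}
\item The family $(x_\alpha)_{\alpha\in\Gamma}$ has no condensation point in $C_p(K)$.
\item There is $y\in C(K)$ such that, for each $t\in K$, one has $|x_\alpha(t)-y(t)|\le\e$ for all but countably many $\alpha\in\Gamma$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $K^*$ be the image of $K$ under $t\mapsto(x_\alpha(t))_\alpha$. It is countably tight, and $C_p(K^*)$ is a closed subspace of $C_p(K)$. So we may assume that $K$ has weight at most $\aleph_1$. Fix a dense set $\{q_\zeta:\zeta<\omega_1\}$ in $K$. Take models as above, with $N_0$ containing $\e$, $(x_\alpha)$ and $(q_\zeta)$. We assume that (2) fails for every uncountable $\Gamma$, and prove (1).

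\emph{Step 1: the failure of (2) is seen by each model.} Put $Q_\xi=\{q_\zeta:\zeta<\xi\}$. By countable tightness, $K=\bigcup_\xi\overline{Q_\xi}$. Let $y\in C(K)$. If for every $\xi$ there were $\alpha_\xi\ge\xi$ with $|x_{\alpha_\xi}-y|\le\e$ on $Q_\xi$, then $\{\alpha_\xi:\xi<\omega_1\}$ would satisfy (2). So for some $\xi$ there is no such $\alpha_\xi$. If $y\in N_i$, the least such $\xi$ is in $N_i$. Thus
\begin{equation}\label{sep}
y\in C(K)\cap N_i,\ \ \alpha\ge\delta_i\quad\Longrightarrow\quad
\exists q\in K\cap N_i\ \ |x_\alpha(q)-y(q)|>\e.
\end{equation}

\emph{Step 2: a cover of $C(K)$ by $\aleph_1$ sets.} Let $\mathcal O_i$ consist of the sets
\[
O(s,t,n)=\{x\in C(K):|x(s)-x(t)|>1/n\},\qquad(s,t)\in P_i,\ n\ge1,
\]
together with $C(K)$ itself when $i=0$. A \emph{cell of level $i$} is a set
\[
O\cap\{x:\|x-y\|<\e\},\qquad O\in\mathcal O_i,\ y\in C(K)\cap N_{i+1}.
\]
The cells cover $C(K)$. Indeed, given $x$, let $j$ be least such that $\|x-y\|<\e$ for some $y\in C(K)\cap N_j$. If $j=0$, take $O=C(K)$. Otherwise $j=l+1$ and $x\notin B_l$. Lemma \ref{pairs} then gives $i\ge l$ and $O\in\mathcal O_i$ with $x\in O$, and $y\in N_{i+1}$.

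\emph{Step 3: the partial order.} Let $\mathcal W_i$ be the countable family of pointwise open sets
\begin{equation}\label{W}
O\cap\{x:|x(q)-y(q)|<\e\text{ for all }q\in Q\},
\end{equation}
where $O\in\mathcal O_i$, $y\in C(K)\cap N_{i+1}$ and $Q\subset K\cap N_{i+1}$ is finite. A condition of $\mathbb P$ is a pair $(a,w)$, where $a\subset\omega_1$ is finite, $w$ is a finite set of pairs $(i,W)$ with $W\in\mathcal W_i$, and
\begin{equation}\label{cond}
\alpha\in a,\ \ (i,W)\in w,\ \ \alpha\ge\delta_{i+1}\quad\Longrightarrow\quad x_\alpha\notin W.
\end{equation}
We call $i$ the level of $(i,W)$. Conditions are extended by enlarging both coordinates.

For each cell of level $i$, the conditions containing some $(i,W)$ with $W$ covering the cell form a dense set. To see this, let the cell be given by $O$ and $y$, and let $(a,w)\in\mathbb P$. For each $\alpha\in a\setminus\delta_{i+1}$, use \eqref{sep} to choose $q\in K\cap N_{i+1}$ with $|x_\alpha(q)-y(q)|>\e$. If $Q$ is the set of these points, then the set \eqref{W} can be added to $w$ at level $i$.

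\emph{Step 4: $\mathbb P$ is ccc.} Let $(a_\xi,w_\xi)$, $\xi<\omega_1$, be conditions. Let $d_\xi$ be the union of $a_\xi$ and the set of levels occurring in $w_\xi$. We may assume that the sets $d_\xi$ form a $\Delta$-system with root $d$, and that $d_\eta\setminus d$ lies above $\eta$ and above $d_\xi$ for all $\xi<\eta$. Since each $\mathcal W_i$ is countable, we may also assume the following.
\begin{itemize}
\item Neither $a_\xi\cap d$ nor the part of $w_\xi$ with levels in $d$ depends on $\xi$.
\item The remaining pairs of $w_\xi$ involve sets $W^\xi_l\subset O(s^\xi_l,t^\xi_l,n)$, $1\le l\le m$, where $m$ and $n$ do not depend on $\xi$, and $(s^\xi_l,t^\xi_l)\in R_\xi$.
\end{itemize}
Let $\xi<\eta$. A pair of $w_\eta$ with level outside $d$ imposes nothing on $a_\xi$, because $\delta_{i+1}>i$. So the union of the two conditions satisfies \eqref{cond} as soon as
\begin{equation}\label{amal}
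|x_\alpha(s^\xi_l)-x_\alpha(t^\xi_l)|<1/n\qquad(\alpha\in a_\eta,\ 1\le l\le m).
\end{equation}

Put $v_\xi=(s^\xi_l,t^\xi_l)_{l=1}^m\in(K^2)^m$ and pick $v\in\bigcap_\eta\overline{\{v_\xi:\xi\ge\eta\}}$. Each coordinate of $v$ lies in every $R_\eta$, and so on the diagonal. By (T1), $v\in\overline{\{v_\xi:\xi<\eta\}}$ for some $\eta<\omega_1$. For this $\eta$, the inequalities \eqref{amal} say that $v_\xi$ belongs to a certain neighbourhood of $v$. Hence they hold for some $\xi<\eta$.

\emph{Step 5: conclusion.} There is $p\in\mathbb P$ all of whose extensions are compatible with uncountably many of the conditions $(\{\alpha\},\emptyset)$. Otherwise some maximal antichain would consist of conditions compatible with only countably many of them. This is impossible, as that antichain is countable.

So for each $\xi<\omega_1$ the set $\{(a,w):a\not\subset\xi\}$ is dense below $p$. By $\MA$ there is a filter meeting these sets and those of Step 3. The union $\Gamma$ of its first coordinates is uncountable. By Step 2, each $x\in C(K)$ belongs to some $W$ with $(i,W)$ occurring in the filter. By \eqref{cond}, this neighbourhood of $x$ contains no $x_\alpha$ with $\alpha\in\Gamma\setminus\delta_{i+1}$. This is (1).
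\end{proof}

\subsection{Consistently, all countable products are Lindel\"of}

Alternative (2) passes to uncountable subfamilies, so it can be arranged in several coordinates at once.

\begin{thm}\label{product} $[\MA]$ For $n\ge1$, let $K_n$ be a countably tight compactum and let $Y_n$ be a closed Lindel\"of subspace of $C_p(K_n)$. Then $\prod_nY_n$ is Lindel\"of.
\end{thm}

\begin{proof}
The product is a subspace of $C_p(Z)$, where $Z$ is the topological sum of the $K_n$. By (T2), it suffices to find a condensation point for any family $x_\alpha=(x^n_\alpha)_n$, $\alpha<\omega_1$, in $\prod_nY_n$.

Since $Y_n$ is Lindel\"of, the first alternative of Theorem \ref{dich} never occurs in it. Repeated use of the second gives uncountable sets $\Gamma_1\supset\Gamma_2\supset\cdots$ and functions $y^n_m\in C(K_n)$, $n\le m$, such that for each $t\in K_n$,
\[
|x^n_\alpha(t)-y^n_m(t)|\le1/m\quad\text{for all but countably many }\alpha\in\Gamma_m.
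\]
It follows that $\|y^n_m-y^n_l\|\le1/m+1/l$. So $(y^n_m)_m$ converges uniformly to some $y^n\in C(K_n)$, with $\|y^n-y^n_m\|\le1/m$.

Let $D\subset Z$ be finite, and take any $m$ with $D\subset K_1\cup\dots\cup K_m$. For all but countably many $\alpha\in\Gamma_m$, the function $x_\alpha$ is within $2/m$ of $y=(y^n)_n$ on $D$. Hence $y$ is a condensation point in $C_p(Z)$. It belongs to $\prod_nY_n$ because that set is closed.
\end{proof}

\begin{cor}\label{positive}\leavevmode
\begin{enumerate}
\item $[\MA]$ Let $K_n$ be compacta. If every $C_p(K_n)$ is Lindel\"of, then so is $\prod_nC_p(K_n)$. The same holds for the spaces $C(K_n)$ with their weak topologies.
\item $[\PFA]$ If $X_n$ are weakly Lindel\"of Banach spaces, then $\prod_n(X_n,w)$ is Lindel\"of. In particular, $X\oplus Y$ is weakly Lindel\"of whenever $X$ and $Y$ are.
\end{enumerate}
\end{cor}

\begin{proof}
The first assertion follows from (T3) and Theorem \ref{product}. For a Banach space $X$, the space $(X,w)$ is the closed subspace of $C_p(B_{X^*})$ formed by the affine functions vanishing at $0$. So (2) follows from (T5). Finally, $B_{C(K)^*}$ is a continuous image of $P(K)^2\times[0,1]$, and the rest of (1) follows from (T4) and (T1).
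\end{proof}

\section{Blowin' in the wind}

Theorem \ref{circle} and Corollary \ref{positive} show that the square problem for $C(K)$, in either topology, is independent of $\mathsf{ZFC}$, with no appeal to large cardinals. For arbitrary Banach spaces the positive half uses $\PFA$. We leave two questions open.
\begin{itemize}
\item $\PFA$ is needed only for (T5). Does $\MA$ already imply that weakly Lindel\"of spaces have countably tight dual balls? If so, Corollary \ref{positive}(2) holds under $\MA$.
\item Theorem \ref{circle} gives a consistent negative answer to Arhangel'ski\u\i's problem for general Tychonoff spaces as well. Is there in $\mathsf{ZFC}$ a Tychonoff space $Z$ with $C_p(Z)$ Lindel\"of and $C_p(Z)^2$ not Lindel\"of? By Corollary \ref{positive}, $\mathsf{ZFC}$ cannot provide a compact one.
\end{itemize}

\end{document}
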